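\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,esint}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\B{\mathcal B}
\def\eps{\varepsilon}
\def\Rm{{\rm Rm}}
\def\dist{{\rm dist}}
\def\step#1#2{\par\smallskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\\}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Metrics without conjugate points]{Rigidity of metrics without conjugate points converging slowly to the Euclidean one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Riemannian metrics on $\R^n$ without conjugate points. We show that such a metric is flat as soon as it approaches the Euclidean one at some power rate, however slow. As a consequence, a complete simply connected manifold of dimension $n\geq3$ without conjugate points, whose curvature is $O(r^{-2-\tau})$ for some $\tau>0$, is the Euclidean space. This is false for $\tau=0$. For $n\geq 3$ we also show that a smoothly asymptotically Euclidean end either is eventually flat or contains conjugate points arbitrarily far out.
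\end{abstract}

\maketitle

\section{Introduction}

This paper deals with smooth Riemannian manifolds \emph{without conjugate points}. This means that no nontrivial Jacobi field vanishes twice. Equivalently, along every geodesic $\gamma$ one has
\begin{equation}\label{index}
I(W,W):=\int |W'|^2-\Rm(W,\dot\gamma,\dot\gamma,W)\,ds\geq0
\end{equation}
for all compactly supported Lipschitz fields $W$. If the manifold is complete and simply connected, then it is diffeomorphic to $\R^n$ and all its geodesics are minimizing. The classical question is when this property forces flatness. It does so on tori, by the theorems of Hopf~\cite{H} and of Burago and Ivanov~\cite{BI94}. On $\R^n$, the answer depends on the behaviour of the metric at infinity.

Let us first see what can go wrong. Take $dr^2+f(r)^2g_{\S^{n-1}}$, with $f$ convex, $f(r)=r$ near $0$, and $f'=1+\eps$ for large $r$. The curvature is nonpositive, so there are no conjugate points, and it is $O(r^{-2})$ with a constant as small as we wish. Hence, being close to the Euclidean metric at infinity is not enough, and one has to ask for convergence.

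At the other extreme, suppose that the metric is exactly Euclidean outside a compact set. Then it is flat, as shown by Green and Gulliver~\cite{GG} for $n=2$ and by Croke~\cite{C91} for every $n$. In the plane the intermediate cases are understood as well: Bangert and Emmerich~\cite{BE} proved that Euclidean area growth already implies flatness. Their proof rests on the Gauss--Bonnet formula.

In higher dimension, two results are closest to ours. Guillarmou, Mazzucchelli and Tzou~\cite{GMT} proved flatness for metrics which have a smooth expansion in powers of $1/|x|$ and agree with the Euclidean one to a sufficiently high order. The gap theorem of Greene and Wu~\cite{GW} allows slow convergence, for instance $|\Rm|=O(r^{-2-\tau})$, but it requires the sectional curvature to have a sign. To the best of our knowledge, the problem has remained open for slowly converging metrics whose curvature may change sign. We consider the following class.

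\begin{definition}\label{defAE}
A metric $g$ on $\{|x|\geq R_0\}\subseteq\R^n$ is \emph{asymptotically Euclidean} if, for some $\tau>0$,
\[
|g-\delta|+|x|\,|\partial g|+|x|^2|\Rm|=O(|x|^{-\tau})\,.
\]
It is \emph{smoothly} so if $\partial^j(g-\delta)=O(|x|^{-\tau-j})$ for every $j\geq0$. A complete manifold is asymptotically Euclidean if its metric is so in a $C^2$ chart covering the complement of a bounded open set.
\end{definition}

Our first result only involves the end. Nothing is assumed about the geodesics which enter the compact part.

\begin{theorem}\label{ends}
Let $n\geq3$, and let $g$ be smoothly asymptotically Euclidean. Then either $g$ is flat outside a compact set, or every region $\{|x|>R\}$ contains a geodesic segment with conjugate endpoints.
\end{theorem}

Together with Croke's theorem, this already solves the problem for smoothly asymptotically Euclidean metrics of any order. Our second result removes the assumption on the higher derivatives.

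\begin{theorem}\label{main}
A complete, simply connected, asymptotically Euclidean manifold of dimension $n\geq2$ without conjugate points is isometric to $\R^n$.
\end{theorem}

\begin{corollary}\label{gap}
Let $M$ be complete, simply connected and without conjugate points, of dimension $n\geq3$. If $|\Rm|=O(r^{-2-\tau})$ for some $\tau>0$, where $r$ is the distance from a point, then $M$ is isometric to $\R^n$.
\end{corollary}

The example above shows that the corollary fails for $\tau=0$, and also for $n=2$. Theorem~\ref{ends} fails for $n=2$, as one sees by taking $f(r)=r-r^{1/2}$ for large $r$.

The main idea comes from the work of De Philippis, Franzina and Pratelli~\cite{DFP} on the isoperimetric problem with density. In their Lemmas~3.4 and~3.5, they assume that an inequality holds for all far balls and integrate it while the ball slides. The intermediate positions cancel, and the far endpoint does not contribute because the density converges. No expansion at infinity is needed. We slide lines instead of balls, with~\eqref{index} as the inequality. As in~\cite{DFP}, we also average over directions through an almost measure preserving change of variable, and we reduce from the sphere to its great circles.

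For Theorem~\ref{main} there are further debts. The outline (geodesics are not deflected, so the decay improves, so integral geometry applies) is that of~\cite{GMT}. The map $F$ in~\eqref{defF} and the inequality~\eqref{pointwise} are modelled on~\cite{BI94,BI10}. The recursion~\eqref{rec} is familiar in tensor tomography, see~\cite{PSU}.

\section{General results about asymptotically Euclidean metrics}

This section contains two preliminary facts. From now on we assume, as we may, that $0<\tau<1$. We write $U_\rho=\{|x|\geq\rho\}$ and, using Cartesian components,
\[
\|T\|_{m,\sigma,U}=\sum_{j\leq m}\sup_U|x|^{\sigma+j}|\partial^jT|\,.
\]
The first fact is that, in suitable coordinates, the metric is almost as close to $\delta$ as the curvature is to $0$.

\begin{lemma}\label{gauge}
For $n\geq3$ there are $\eps_0,C>0$, depending only on $n$ and $\tau$, with the following property. Let $\|g-\delta\|_{34,\tau,U_1}\leq\eps\leq\eps_0$, let $1\leq\rho\leq2$, and set
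\[
\kappa=\kappa(\rho)=\sup_{U_\rho}|x|^{2+\tau}|\Rm|\,.
\]
Then there is a diffeomorphism $y$ of $\R^n$, with $|Dy-{\rm Id}|\leq1/2$ everywhere and $|y-x|\leq|x|/2$ on $U_\rho$, such that $K=y(\overline B_\rho)$ is convex, $B_{1/2}\subseteq K\subseteq B_3$, and
\[
\|y_*g-\delta\|_{3,\tau,\R^n\setminus K}\leq C\kappa^{7/8}\,.
\]
\end{lemma}
\begin{proof}
Let $\omega_0$ be the connection matrix of the orthonormal coframe $\theta_0=g^{1/2}dx$, so that $\|\omega_0\|_{33,1+\tau,U_1}\leq C\eps$. By the contraction principle, the equation
\[
O(x)={\rm Id}-\int_1^\infty O(sx)\,(\omega_0)_{sx}(x)\,ds
\]
has a solution with $\|O-{\rm Id}\|_{33,\tau,U_1}\leq C\eps$. It is orthogonal because $\omega_0$ is skew. The connection matrix $\omega=O\omega_0O^{-1}-dO\,O^{-1}$ of $\theta=O\theta_0$ vanishes on radial vectors. Therefore, if $\Omega$ is its curvature, for every vector $v$ we have
\[
\frac d{ds}\big(s\,\omega_{sx}(v)\big)=s\,\Omega_{sx}(x,v)\,.
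\]
Since $s\,\omega_{sx}\to0$ as $s\to\infty$, integration gives $|\omega|\leq C\kappa|x|^{-1-\tau}$ on $U_\rho$. The same bound holds for $\alpha=d\theta=-\omega\wedge\theta$. We also have $\|\alpha\|_{32,1+\tau,U_1}\leq C\eps$, so interpolation on the annuli $\{2^j\rho\leq|x|\leq2^{j+1}\rho\}$ yields
\[
\|\alpha\|_{4,1+\tau,U_\rho}\leq C\kappa^{7/8}\,.
\]
The restriction of $\alpha$ to $\partial B_\rho$ is exact. By Hodge theory it has a primitive $\eta_0$ with $C^3$ norm at most $C\kappa^{7/8}$. In polar coordinates, set $\eta=\eta_0+\int_\rho^r\iota_{\partial_r}\alpha\,dr$. Then $d\eta=\alpha$ and, since $\tau<1$, $\|\eta\|_{3,\tau,U_\rho}\leq C\kappa^{7/8}$.

As $U_\rho$ is simply connected, $\theta-\eta=dy$ for some $y:U_\rho\to\R^n$, and we can ask that $y=x$ at one point of $\partial B_\rho$. We have $\|dy-dx\|_{3,\tau,U_\rho}\leq C\eps^{7/8}$, so $y-x$ extends to $B_\rho$ with $C^4$ norm at most $C\eps^{7/8}$ there. For small $\eps_0$ the extension is a diffeomorphism with the stated bounds, and $K$ is convex because it is $C^2$ close to a ball. The last estimate follows from $g=\sum_i(dy^i+\eta^i)^2$.
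\end{proof}

The second fact is a form of the parallel postulate: through every point there is exactly one geodesic with a given direction at infinity.

\begin{lemma}\label{parallel}
Let $M$ be as in Theorem~\ref{main}. There are unit vector fields $V_\xi$, $\xi\in\S^{n-1}$, of class $C^1$ in $(x,\xi)$, with the following properties.
\begin{enumerate}
\item[(i)] For every $x$, the map $\xi\mapsto V_\xi(x)$ is an odd diffeomorphism onto the unit sphere $S_xM$. Its inverse $\xi(x,u)$ is invariant under the geodesic flow.
\item[(ii)] In the chart, $|V_\xi-\xi|+|D_\xi(V_\xi-\xi)|\leq C|x|^{-\tau}$.
\item[(iii)] Each $V_\xi$ is a gradient.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $o\in M$ and let $r=1+\dist(o,\cdot)$, which is comparable with $|x|$ in the chart. Let $\gamma$ be the geodesic with initial data $(x,u)\in SM$. It is minimizing, so $r(\gamma(s))\geq|s|-r(x)$. The Christoffel symbols $\Gamma$ are $O(r^{-1-\tau})$. Hence, in the chart, the limit
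\[
\xi(x,u)=\lim_{s\to+\infty}\dot\gamma(s)\in\S^{n-1}
\]
exists locally uniformly, and it is invariant under the flow. Join $\gamma(-s)$ to $\gamma(s)$ by a coordinate segment, going around a fixed ball if necessary. This gives $2s\leq s|\xi(x,u)-\xi(x,-u)|+o(s)$, whence
\begin{equation}\label{odd}
\xi(x,-u)=-\xi(x,u)\,.
\end{equation}

A Jacobi field satisfies $|J''|\leq Cr^{-2-\tau}|J|$. By Gronwall's lemma $|J|=O(s)$, and $J'(s)$ has a limit $J'(\infty)$ in the chart, locally uniformly in the initial data. The derivative of $\dot\gamma(s)$ along a variation with Jacobi field $J$ is $J'-\Gamma(\dot\gamma,J)$. Thus $\xi$ is $C^1$, and its derivative along the variation is $J'(\infty)$. If $J'(\infty)=0$, then $|J'(s)|\leq C\int_s^\infty t^{-2-\tau}|J(t)|\,dt$ for large $s$. Using this finitely many times to improve the bound $|J|=O(s)$, we find that $J$ is bounded on $[0,\infty)$.

Suppose that $J(0)=0$ and $J'(\infty)=0$. Let $\chi$ be a cut-off function equal to $1$ near $0$, and set $W_T=\chi(s/T)J$ for $s\geq0$ and $W_T=0$ for $s<0$. Then
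\[
I(W_T,W_T)=T^{-2}\int_0^\infty\chi'(s/T)^2|J|^2\,ds\longrightarrow0\,.
\]
On the other hand, if $Z$ is a fixed compactly supported field with $Z(0)=J'(0)$, then $I(W_T,Z)=-|J'(0)|^2$ for large $T$. By~\eqref{index} and the Cauchy--Schwarz inequality, $J'(0)=0$. So $\xi(x,\cdot)$ is a local diffeomorphism, and hence a covering.

Now let $s_0$ minimize $r\circ\gamma$. Since $|s-s_0|\leq2r(\gamma(s))$, we have $3r(\gamma(s))\geq r(\gamma(s_0))+|s-s_0|$. If $s_0\leq0$, it follows that $3r(\gamma(s))\geq r(x)+s$ for all $s\geq0$. For far $x$, the geodesic and Jacobi equations then give
\[
|\xi(x,u)-u|\leq Cr(x)^{-\tau}\,,\qquad |J'(\infty)-J'(0)|\leq Cr(x)^{-\tau}|J'(0)|\quad\hbox{if }J(0)=0\,.
\]
If $s_0>0$, we apply these estimates to $-u$ and use~\eqref{odd}. Hence $\xi(x,\cdot)$ is $O(r^{-\tau})$ close in $C^1$ to the inclusion of $S_xM$ in $\R^n$. It has degree $\pm1$ for far $x$, and so for all $x$ by continuity. It is therefore a diffeomorphism, and its inverse $V_\xi(x)$ satisfies (i) and (ii).

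Finally, for $X_1,X_2\in T_xM$ consider the Jacobi fields with $J_i(0)=X_i$ and $J_i'(0)=\nabla_{X_i}V_\xi$. They come from variations with $\xi$ fixed, so $J_i'(\infty)=0$ and $J_i$ is bounded on $[0,\infty)$. The constant $\langle J_1',J_2\rangle-\langle J_1,J_2'\rangle$ must then vanish. Thus $\nabla V_\xi$ is symmetric, and (iii) follows because $M$ is simply connected.
\end{proof}

Write $V_\xi=\nabla b_\xi$ with $b_\xi(o)=0$. In the Euclidean space $b_\xi$ is linear in $\xi$. In general, we separate the linear part by setting
\begin{equation}\label{defF}
F=n\fint_{\S^{n-1}}b_\xi\,\xi\,d\xi\,,\qquad\beta_\xi=b_\xi-\xi\cdot F\,.
\end{equation}
Then $\beta_\xi$ is odd in $\xi$, and by construction and Lemma~\ref{parallel},
\begin{gather}
\fint_{\S^{n-1}}\beta_\xi(x)\,\xi\,d\xi=0\quad\hbox{for every }x\in M\,,\label{moment}\\
|dF-dx|+|d\beta_\xi|+|D_\xi d\beta_\xi|\leq C|x|^{-\tau}\quad\hbox{in the chart}\,.\label{decay}
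\end{gather}

\section{Proof of the main results}

Let us explain the plan, starting with Theorem~\ref{ends}. By~\eqref{index}, the curvature of a far plane has nonpositive integral along each of its lines, up to a quadratic error. When a line slides across the plane, these integrals add up to zero. So they are all quadratically small, and the curvature is much smaller than $g-\delta$. By Lemma~\ref{gauge}, this makes $g-\delta$ smaller in new coordinates. We can then start again, giving up a thin shell each time.

This iteration uses up derivatives, so for Theorem~\ref{main} we slide along the true geodesics instead. Now the cancellation is exact, and the remaining boundary term is controlled by $\beta$ on a far annulus $A_R=\{R<|x|<2R\}$. The bound~\eqref{decay} is too weak to make that term vanish, and the most delicate point is to improve it.

Here are the three statements we need. We first deduce the theorems from them, and then devote a subsection to each.

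\begin{prop}\label{slide}
There are $c_0,C>0$, depending only on $n$ and $\tau$, with the following property. Let $K$ be closed, $B_{1/2}\subseteq K\subseteq B_3$, and let $g=\delta+h$ be a metric without conjugate points on $\R^n\setminus K$. Suppose that $\|h\|_{3,\tau,\R^n\setminus K}\leq\mu\leq c_0d$, where $0<d\leq1$. Let $\Pi$ be an affine $2$-plane with $\dist(\Pi,K)\geq d$, and let $v,e$ be a Euclidean orthonormal pair parallel to $\Pi$. Then
\[
|\Rm(e,v,v,e)|\leq C\mu^{4/3}\,\dist(0,\Pi)^{-2-\tau}\quad\hbox{on }\Pi\,.
\]
\end{prop}

\begin{prop}\label{flux}
Let $M$ be as in Theorem~\ref{main}. If $M$ is not flat, then there is $c>0$ such that, for all large $R$,
\[
\sup_\xi\int_{A_R}|d\beta_\xi|\geq cR^\tau\,.
\]
\end{prop}

\begin{prop}\label{integr}
Let $M$ be as in Theorem~\ref{main}. Then $\sup_\xi\|d\beta_\xi\|_{L^s(M)}<\infty$ for every $s>1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{ends}]
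Suppose that some region $\{|x|>R\}$ contains no segment with conjugate endpoints. After a dilation, this is true of $U_1$, and $\|g-\delta\|_{34,\tau,U_1}\leq\eps$ with $\eps$ as small as we like. In particular, $\kappa(1)\leq C\eps\leq1$. We claim that
\begin{equation}\label{iter}
\kappa(\rho+d)\leq Cd^{-7}\kappa(\rho)^{7/6}\qquad\hbox{for }1\leq\rho<\rho+d\leq2\,,
\end{equation}
with $C=C(n,\tau)$. Use the coordinates of Lemma~\ref{gauge}, and let $\mu=C\kappa(\rho)^{7/8}$ be the bound given there. If $\mu>c_0d/32$, then~\eqref{iter} is trivial, so assume the opposite.

Let $y$ be the image of a point of $U_{\rho+d}$. Then $\dist(y,K)\geq\max\{d/2,|y|-3\}\geq d|y|/8$. By convexity, there is a unit vector $\nu$ with $(y-z)\cdot\nu\geq d|y|/8$ for all $z\in K$. As $|y-z|\leq7|y|$, we still have $(y-z)\cdot\nu'\geq d|y|/16$ for all unit vectors $\nu'$ with $|\nu'-\nu|\leq d/112$.

Since $n\geq3$, we can choose an orthonormal pair $(v_0,e_0)$ orthogonal to $\nu$. For a small dimensional constant $c$, every pair $(v,e)\in\R^{2n}$ within distance $cd$ of $(v_0,e_0)$ is orthogonal to one of these vectors $\nu'$. The plane through $y$ spanned by such a pair has distance at least $d|y|/16\geq d/32$ from $K$, and so also from the origin. Proposition~\ref{slide} gives
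\[
|\Rm_y(e,v,v,e)|\leq Cd^{-3}\mu^{4/3}|y|^{-2-\tau}\,.
\]
We have bounded a polynomial of degree $4$ on a ball of radius $cd$. Its coefficients satisfy the same bound with an extra factor $Cd^{-4}$, and they determine $\Rm_y$ linearly. This proves~\eqref{iter}.

The numbers $\kappa_j=\kappa(2-2^{-j})$ thus satisfy $\kappa_{j+1}\leq C2^{7j}\kappa_j^{7/6}$. If $\eps$ is so small that $C\kappa_0^{1/6}\leq2^{-42}$, induction gives $\kappa_j\leq2^{-42j}\kappa_0$. Hence $\kappa(2)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{integr} and H\"older's inequality, $\int_{A_R}|d\beta_\xi|\leq C_sR^{n(1-1/s)}$ for every $s>1$, uniformly in $\xi$. For $s$ close to $1$ this is $o(R^\tau)$, so $M$ is flat by Proposition~\ref{flux}. Being complete and simply connected, it is $\R^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gap}]
The injectivity radius is infinite, so balls of radius $t$ have volume at least $c_nt^n$ by~\cite[Proposition~14]{C80}. We now use the theorem of Bando, Kasue and Nakajima~\cite[Theorem~1.1]{BKN}. It applies to a complete one-ended manifold of dimension $n\geq3$ with this volume growth and with $|\Rm|=O(r^{-2-\tau})$. It states that the end is a quotient of $\{|x|\geq R_0\}$ by a finite subgroup of $O(n)$ acting freely, with $|g-\delta|+|x||\partial g|=O(|x|^{-\tau'})$ for some $\tau'>0$. Here the group is trivial, because $M$ is diffeomorphic to $\R^n$ and hence simply connected at infinity. So Theorem~\ref{main} applies.
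\end{proof}

\subsection{Proof of Proposition~\ref{slide}}

Set $p=\dist(0,\Pi)\geq1/2$, and define on $\Pi$ the linearized curvature
\[
k=\partial_v\partial_eh(v,e)-\tfrac12\,\partial_v^2h(e,e)-\tfrac12\,\partial_e^2h(v,v)\,.
\]
This function does not depend on the orthonormal pair $v,e$ parallel to $\Pi$, and
\begin{equation}\label{lin}
|\Rm(e,v,v,e)-k|\leq C\mu^2|x|^{-2-2\tau}\,.
\end{equation}
So it is enough to estimate $k$, which we do in three steps.

\step{I}{The inequality on a single line.}
Let $\ell(s)=z+sv$ be a line in $\Pi$, with $z\perp v$. Notice that
\[
\dist(\ell(s),K)\geq\max\{d,|\ell(s)|-3\}\geq d|\ell(s)|/4\,.
\]
Let $\gamma$ be the geodesic with $\gamma(0)=z$ and $\dot\gamma(0)=v$, and let $E$ be the parallel field with $E(0)=e$. As long as $|\gamma-\ell|\leq d|\ell|/8$, the Christoffel symbols along $\gamma$ are bounded by $C\mu|\ell|^{-1-\tau}$, and therefore
\[
|\dot\gamma-v|+|E-e|\leq C\mu|z|^{-\tau}\,,\qquad|\gamma(s)-\ell(s)|\leq C\mu|z|^{-\tau}|s|\,.
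\]
If $c_0$ is small, by continuity $\gamma$ is defined on all of $\R$, avoids $K$, and satisfies these bounds. Since $|\Rm|+|x||\partial\Rm|\leq C\mu|x|^{-2-\tau}$, from~\eqref{lin} we get
\[
\big|\Rm_{\gamma(s)}(E,\dot\gamma,\dot\gamma,E)-k(\ell(s))\big|\leq C\mu^2|z|^{-\tau}|\ell(s)|^{-2-\tau}\,.
\]
Taking $W=\chi(s/T)E$ in~\eqref{index} and letting $T\to\infty$, we find $\int_\R\Rm(E,\dot\gamma,\dot\gamma,E)\,ds\leq0$. Hence
\begin{equation}\label{oneline}
\int_\ell k\leq C\mu^2|z|^{-1-2\tau}\,.
\end{equation}

\step{II}{Sliding the line.}
Let $z_0$ be the point of $\Pi$ closest to the origin, $\ell_t=z_0+te+\R v$, and $\Phi(t)=\int_{\ell_t}k$. By~\eqref{oneline}, the positive part of $\Phi$ has integral at most $C\mu^2p^{-2\tau}$. The terms of $k$ containing $\partial_v$ have zero integral on each $\ell_t$. When we integrate the remaining one in $t$, only the extreme positions survive:
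\[
\int_{-T}^T\Phi\,dt=\frac12\int_{\ell_{-T}}\partial_eh(v,v)-\frac12\int_{\ell_T}\partial_eh(v,v)=O(T^{-\tau})\,.
\]
So $\Phi$, which is integrable, has zero integral. Consequently,
\begin{equation}\label{L1}
\int_\R|\Phi|\,dt\leq C\mu^2p^{-2\tau}\,.
\end{equation}

\step{III}{Conclusion.}
The Fourier transform of $\Phi$ is the restriction to $\R e$ of the Fourier transform of $k\in L^1(\Pi)$. As~\eqref{L1} holds for every direction $e$ in $\Pi$, we have $|\hat k|\leq C\mu^2p^{-2\tau}$ everywhere. Let $\varphi$ be a standard mollifier on $\Pi$ at scale $\lambda p$. Since $|\nabla k|\leq C\mu p^{-3-\tau}$,
\[
|k|\leq|k*\varphi|+|k-k*\varphi|\leq C\lambda^{-2}\mu^2p^{-2-2\tau}+C\lambda\mu\,p^{-2-\tau}\,.
\]
The choice $\lambda=\mu^{1/3}$ and~\eqref{lin} complete the proof.\qed

\subsection{Proof of Proposition~\ref{flux}}

Consider the continuous function
\[
\mathcal D(x)=\fint_{\S^{n-1}}|d\beta_\xi(x)|^2\,d\xi\,.
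\]
If $\mathcal D\equiv0$, then $|d(\xi\cdot F)|=1$ for all $\xi\in\S^{n-1}$, so $F$ is a local isometry. Since $M$ is not flat, we have $\mathcal D\not\equiv0$.

\step{I}{Sliding along the geodesics.}
Fix a large $R$, and let $\bar\beta_\xi$ be the mean of $\beta_\xi$ over $A_R$. On $SM$ define the $C^1$ function
\[
\Psi(x,u)=\beta_\xi(x)-\bar\beta_\xi\,,\qquad\hbox{where }\xi=\xi(x,u)\,.
\]
Let $X$ be the generator of the geodesic flow. Since $\xi$ is invariant and $\nabla b_\xi(x)=u$,
\[
X\Psi=d\beta_\xi(u)=1-\xi\cdot dF(u)\geq\tfrac12\big(1-|dF(u)|^2\big)\,.
\]
The mean of $|dF(u)|^2$ over $S_xM$ is $|dF|^2/n$. By~\eqref{moment}, we also have $1=\fint|db_\xi|^2\,d\xi=|dF|^2/n+\mathcal D$. Therefore
\begin{equation}\label{pointwise}
\fint_{S_xM}X\Psi\,du\geq\tfrac12\,\mathcal D(x)\,.
\end{equation}
Let $\phi\geq0$ be equal to $1$ on the compact region enclosed by $\{|x|=R\}$, vanish for $|x|\geq2R$, and satisfy $|d\phi|\leq C/R$. The flow preserves the Liouville measure, so $X(\phi\Psi)$ has zero integral. Thus
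\begin{equation}\label{bdry}
\frac12\int_M\phi\,\mathcal D\leq\frac CR\int_{A_R}|Y|\,,\qquad\hbox{where }Y(x)=\fint_{S_xM}\Psi(x,u)\,u\,du\,.
\end{equation}

\step{II}{The boundary term.}
We change variable by $u=V_\xi(x)$. By Lemma~\ref{parallel}, on $A_R$ the Jacobian $j_\xi$ is $1+O(R^{-\tau})$, and $V_\xi=\xi+O(R^{-\tau})$. Condition~\eqref{moment} holds for $\bar\beta_\xi$ as well. So, in the chart,
\[
|Y|=\bigg|\fint(\beta_\xi-\bar\beta_\xi)(j_\xi V_\xi-\xi)\,d\xi\bigg|\leq CR^{-\tau}\fint|\beta_\xi-\bar\beta_\xi|\,d\xi\,.
\]
By the Poincar\'e inequality on $A_R$, the right side of~\eqref{bdry} is at most $CR^{-\tau}\sup_\xi\int_{A_R}|d\beta_\xi|$. For large $R$ the left side is bounded below by a positive constant.\qed

\subsection{Proof of Proposition~\ref{integr}}

We need two technical lemmas on the Euclidean space, where $\|\cdot\|_q$ denotes the norm of $L^q(\R^n)$. Fix a great circle $\theta\mapsto\xi_\theta$ of $\S^{n-1}$, parametrized by arc length, and let $e_\theta=d\xi_\theta/d\theta$. Write the projection of a frequency $\zeta\in\R^n$ on the plane of the circle as $\zeta'=|\zeta'|e_\vartheta$, so that
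\begin{equation}\label{angles}
\zeta\cdot\xi_\theta=|\zeta'|\sin(\theta-\vartheta)\,,\qquad\zeta\cdot e_\theta=|\zeta'|\cos(\theta-\vartheta)\,.
\end{equation}
Let $\B$ be the Fourier multiplier with symbol $e^{2i\vartheta}$. For a $\pi$-periodic function $f$, we denote by $f_m$ the coefficient of $e^{2im\theta}$ in its Fourier series. No constant below depends on the circle.

\begin{lemma}\label{mult}
Let $1<q<\infty$. If $T(\theta)=\sum_jT_je^{2ij\theta}$ is a finite sum with $T_j\in L^q(\R^n)$, then
\[
\Big\|\sum_j\B^jT_j\Big\|_q\leq C_q\int_0^\pi\|T(\theta)\|_q+\|T'(\theta)\|_q\,d\theta\,.
\]
Moreover, for $2<P<\infty$ there is $\sigma>0$ such that $\|\B^j\|_{L^P\to L^P}\leq C_Pj^{1-\sigma}$ for all $j\geq1$.
\end{lemma}
\begin{proof}
For every integer $j$,
\[
e^{2ij\vartheta}=\frac{e^{-i\vartheta}}4\int_0^{2\pi}{\rm sign}\big(\sin(\vartheta-\theta)\big)\,\frac d{d\theta}e^{i(2j+1)\theta}\,d\theta\,.
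\]
Let $\mathcal R$ and $H_\theta$ have symbols $e^{-i\vartheta}$ and ${\rm sign}(\sin(\vartheta-\theta))$. Then
\[
\sum_j\B^jT_j=\frac14\,\mathcal R\int_0^{2\pi}H_\theta\big[(e^{i\theta}T)'(\theta)\big]\,d\theta\,.
\]
The operator $\mathcal R$ is a combination of Riesz transforms in two of the variables. By~\eqref{angles}, $H_\theta$ is a multiple of the Hilbert transform in the direction $\xi_\theta$. All these operators are uniformly bounded on $L^q$, which gives the first claim. In particular, $\B^j$ has norm at most $Cj$ on $L^{2P}$. It has norm $1$ on $L^2$, so the second claim follows from the Riesz--Thorin theorem.
\end{proof}

\begin{lemma}\label{linear}
Let $G_\xi$, $\xi\in\S^{n-1}$, be curl-free vector fields on $\R^n$, of class $C^1$ in $(y,\xi)$, odd in $\xi$, and such that $\fint G_\xi\otimes\xi\,d\xi=0$. Let $h$ be a continuous field of symmetric matrices, and assume that
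\[
|G_\xi|+|D_\xi G_\xi|+|h|\leq C(1+|y|)^{-\tau}\,.
\]
Set $N_\xi=\xi\cdot G_\xi-h(\xi,\xi)$. If $\sup_\xi(\|N_\xi\|_q+\|D_\xi N_\xi\|_q)<\infty$ for some $1<q<\infty$, then $\sup_\xi\|G_\xi\|_s<\infty$ for every $s>q$.
\end{lemma}
\begin{proof}
Fix $P>n/\tau$, so that $P>2$. Along the great circle, consider
\[
a(\theta)=\xi_\theta\cdot G_{\xi_\theta}\,,\qquad c(\theta)=e_\theta\cdot G_{\xi_\theta}\,,\qquad Q(\theta)=h(\xi_\theta,\xi_\theta)\,,
\]
together with $N=a-Q$, $w=c-\frac12Q'$ and $z=c-ia$. All these functions are $\pi$-periodic, and Lipschitz with values in $L^P$. The function $N$ is also Lipschitz with values in $L^q$.

\step{I}{A recursion for the Fourier coefficients.}
Since $G_{\xi_\theta}$ is curl-free, $\partial_{\xi_\theta}c=\partial_{e_\theta}a$. Test this with Schwartz functions whose Fourier transforms have compact support in $\{\zeta'\neq0\}$; these are dense in the dual of $L^P$. By~\eqref{angles}, the multiplier $\sin(\theta-\vartheta)$ applied to $c$ equals the multiplier $\cos(\theta-\vartheta)$ applied to $a$. Equivalently,
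\[
e^{2i\theta}(c-ia)=\B(c+ia)\,,\qquad\hbox{that is,}\qquad z_m=\B(z_{m+1}+2ia_{m+1})\,.
\]
Now $Q_m=0$ for $m\geq2$. So, for $m\geq1$, we have $a_{m+1}=N_{m+1}$ and $w_m=c_m-iQ_m=z_m+iN_m$. Iterating $L$ times, we obtain
\begin{equation}\label{rec}
w_m=iN_m+2i\sum_{j=1}^L\B^jN_{m+j}+\B^Lz_{m+L}\qquad\hbox{for }m\geq1\,.
\end{equation}

\step{II}{The estimate on a great circle.}
For $0<\eps<1/4$, set
\[
\Lambda(\theta)=\sum_{m\geq1}(1-\eps)^me^{-2im\theta}\,,\qquad T(\theta)=\Lambda(\theta)\big(N(\theta)-N(0)\big)\,.
\]
For $j\geq0$ we have $T_j=\sum_{m\geq1}(1-\eps)^mN_{m+j}$, so~\eqref{rec} gives
\begin{equation}\label{abel}
\sum_{m\geq1}(1-\eps)^mw_m=\Big(iT_0+2i\sum_{j=1}^L\B^jT_j\Big)+\B^L\sum_{m\geq1}(1-\eps)^mz_{m+L}\,.
\end{equation}
Take $L=\lceil\eps^{-2/\sigma}\rceil$, with $\sigma$ as in Lemma~\ref{mult}. Since $\|z_m\|_P\leq C/m$, the last term has $L^P$ norm at most $C\eps^{-1}L^{-\sigma}\leq C\eps$.

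For $|\theta|\leq\pi/2$ we have
\[
|\Lambda|\leq\frac C{\eps+|\theta|}\,,\qquad|\Lambda'|\leq\frac C{(\eps+|\theta|)^2}\,,\qquad\|N(\theta)-N(0)\|_q\leq C|\theta|\,.
\]
Hence $\int_0^\pi\|T\|_q+\|T'\|_q\,d\theta\leq C|\log\eps|$. The partial sum $\sum_{j=1}^LT_je^{2ij\theta}$ is the convolution of $T$ with a kernel whose $L^1$ norm is at most $C\log L\leq C|\log\eps|$. By Lemma~\ref{mult}, the bracket in~\eqref{abel} has $L^q$ norm at most $C|\log\eps|^2$.

As $w$ is real, its Poisson mean at $\theta=0$ is $w_0+2\,{\rm Re}\sum_{m\geq1}(1-\eps)^mw_m$. As $w$ is Lipschitz, this mean differs from $w(0)$ by at most $C\eps|\log\eps|$ in $L^P$. Altogether,
\[
w(0)-w_0=f+\tilde f\,,\qquad\|f\|_q\leq C|\log\eps|^2\,,\qquad\|\tilde f\|_P\leq C\sqrt\eps\,.
\]
Given $0<\lambda<1/2$, choose $\eps=\lambda^2$. Chebyshev's inequality gives
\[
\big|\{|w(0)-w_0|>2\lambda\}\big|\leq C\lambda^{-q}|\log\lambda|^{2q}+C\,.
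\]
Since $w$ is bounded, $\|w(0)-w_0\|_s\leq C_s$ for all $s>q$. The origin of the angle is arbitrary, so
\begin{equation}\label{circle}
\|w(\theta)-w(0)\|_s\leq C_s\qquad\hbox{for all }\theta\,.
\end{equation}

\step{III}{From the circles to the sphere.}
Let $W_\xi=G_\xi-h\xi$, so that $\xi\cdot W_\xi=N_\xi$ and $e_\theta\cdot W_{\xi_\theta}=w(\theta)$. Any two unit vectors can be written as $\xi=\xi_0$ and $\xi'=\xi_\theta$ on some great circle. Then
\[
\xi'\cdot W_\xi+\xi\cdot W_{\xi'}=(N_\xi+N_{\xi'})\cos\theta+\big(w(0)-w(\theta)\big)\sin\theta\,.
\]
The right side is uniformly bounded in $L^s$, by~\eqref{circle} and because $N_\xi$ is bounded in $L^q\cap L^\infty$. Letting $\xi'$ run through the standard basis, we find that $G_\xi=A\xi+E_\xi$, where the matrix field $A$ does not depend on $\xi$ and $\sup_\xi\|E_\xi\|_s<\infty$. The moment condition gives $A=-n\fint E_\xi\otimes\xi\,d\xi\in L^s$, and the lemma follows.
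\end{proof}

\begin{proof}[Proof of Proposition~\ref{integr}]
By~\eqref{decay}, $|F-x|=O(|x|^{1-\tau})$. Cutting off $F-x$ on a far annulus, we see that $F$ agrees near infinity with a $C^2$ diffeomorphism of $\R^n$. So we can use $y=F$ as a chart at infinity. In this chart, write $g^{-1}={\rm Id}-2h$, and let $G_\xi$ be the Euclidean gradient of $\beta_\xi$. Then $h$, $G_\xi$ and $D_\xi G_\xi$ are $O(|y|^{-\tau})$.

Since $b_\xi=\xi\cdot y+\beta_\xi$, the equation $|db_\xi|_g=1$ becomes
\[
N_\xi:=\xi\cdot G_\xi-h(\xi,\xi)=2h(\xi,G_\xi)+h(G_\xi,G_\xi)-\tfrac12|G_\xi|^2\,.
\]
In particular, $|h(\xi,\xi)|\leq C|G_\xi|$ for all $\xi$. Differentiating the right side in $\xi$ as well, we get
\begin{equation}\label{quad}
|h|\leq C\fint|G_\xi|\,d\xi\,,\qquad|N_\xi|+|D_\xi N_\xi|\leq C(1+|y|)^{-\tau}\big(|h|+|G_\xi|\big)\,.
\end{equation}
Multiply $\beta_\xi$ and $h$ by a fixed smooth function which vanishes on a large ball and equals $1$ near infinity, and redefine $G_\xi$ and $N_\xi$ accordingly. These objects are now defined on all of $\R^n$, and~\eqref{quad} holds up to bounded terms supported in a fixed compact set. By~\eqref{moment}, the structural assumptions of Lemma~\ref{linear} are satisfied.

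Fix $P>n/\tau$, and suppose that $\sup_\xi\|G_\xi\|_s<\infty$. This is true for $s=P$. By~\eqref{quad} and H\"older's inequality, $N_\xi$ and $D_\xi N_\xi$ are uniformly bounded in $L^q$ whenever $1<q\leq s$ and $1/q\leq1/s+1/P$. By Lemma~\ref{linear}, we can then replace $s$ with any exponent larger than such a $q$. Every $s>1$ is reached in finitely many steps. Since $d\beta_\xi$ is uniformly bounded on compact subsets of $M$, the proof is complete.
\end{proof}

\begin{remark}{\rm
Theorem~\ref{main} extends the volume rigidity of~\cite{BE} to asymptotically conical manifolds of dimension $n\geq3$. Let $M$ be complete, simply connected and without conjugate points. Suppose that its end converges at a power rate, with two derivatives, to the cone over a closed manifold $\Sigma$. Geodesic segments of the cone which avoid the vertex are limits of minimizing segments, so they minimize. Hence $\Sigma$ has injectivity radius at least $\pi$. Berger's theorem~\cite{B} then says that $|\Sigma|\geq|\S^{n-1}|$, with equality only for the unit round sphere. So the asymptotic volume ratio of $M$ is at least $1$, and by Theorem~\ref{main} it equals $1$ only for $\R^n$.}
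\end{remark}

\begin{remark}{\rm
Both proofs use $\tau>0$. We do not know whether Corollary~\ref{gap} remains true under the sole assumption $|\Rm|=o(r^{-2})$.}
\end{remark}

\end{document}
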